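\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\ess}{\sigma_{\mathrm{ess}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\bka}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent\textsc{Proof:}\ }
\newcommand{\epf}{\hspace*{\fill}{\bf\small Q.E.D.}\par\medskip}

\begin{document}

\title{Generic Absence of Embedded Eigenvalues for Schr\"odinger Operators with Many Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}
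\maketitle

\begin{abstract}
We study $n$ quantum particles in $\R^d$ with smooth one-body and two-body potentials. The particles may be distinguishable, or spinless bosons or fermions, and the pair potential may be required to be radial and repulsive. We prove that for Baire generic potentials the Hamiltonian has no eigenvalue in its essential spectrum, thresholds included. No many-body force is added, and neither smallness nor a Fermi golden rule is assumed. It follows that a generic repulsive system ejects particles until the excitation energy of those that remain is below a bound independent of their number.
\end{abstract}

\section{Introduction}

Consider the Schr\"odinger operator of $n\ge1$ particles in $\R^d$, $d\ge1$,
\begin{equation}\label{H}
H=-\Delta+U,\qquad U(X)=\sum_{j=1}^nV_j(x_j)+\sum_{i<j}w_{ij}(x_i-x_j),
\end{equation}
where $X=(x_1,\dots,x_n)$ and the potentials are real and tend to zero at infinity. By the HVZ theorem \cite{RS} the essential spectrum is a half-line. An eigenvalue in this half-line is called \emph{embedded}. It belongs to a state that has enough energy to break up but never does. One expects this to be an accident, destroyed by a typical change of the forces. Our aim is to prove that it is.

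For well-behaved potentials there are no positive eigenvalues \cite{FH2}. Negative embedded eigenvalues do occur once $n\ge2$. Howland \cite{Hw} and Simon \cite{Si} showed, under analyticity assumptions, that a perturbation $B$ removes such an eigenvalue if the \emph{Fermi golden rule} holds. For a simple eigenvalue this means that $(\Phi,B\Psi)\ne0$, where $\Psi$ is the eigenfunction and $\Phi$ is some scattering state of the same energy.

The closest earlier work is that of Agmon, Herbst and Skibsted \cite{AHS}. They removed the analyticity assumptions and proved that, in the \emph{generalized} $n$-body problem, there are generically no embedded non-threshold eigenvalues. That problem admits potentials depending on all the coordinates at once. With such a $B$ one can arrange $(\Phi,B\Psi)\neq0$, because $\bar\Phi\Psi\not\equiv0$ by unique continuation. An abstract version of the golden rule criterion is given in \cite{FMS}, and the perturbations that preserve an embedded eigenvalue are studied in \cite{AHM}.

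The physical class \eqref{H} is much smaller. In it, $(\Phi,B\Psi)$ sees only the one- and two-particle marginals of $\bar\Phi\Psi$, and unique continuation does not prevent these from vanishing. To our knowledge, generic absence of embedded eigenvalues has remained open in this class.

A parallel question arises for the nonlinear Schr\"odinger equation with a potential. There a nonlinear golden rule makes excited states radiate, so that solutions relax to a ground state. This was shown for two bound states in \cite{TY,SW} and for many bound states by Tsai \cite{T}; see also \cite{CM}. In this paper we treat the linear many-body problem.

We work under the following hypotheses. Write $\Sch$ for the real Schwartz space on $\R^d$. The symbols $V_j^\circ,w_{ij}^\circ$ denote fixed real smooth functions, possibly zero, whose derivatives of order $k\ge0$ are $O(\bka x^{-\mu-k})$ for some $\mu>0$.

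\medskip
\noindent{\bf Assumption A0}: The particles are of one of three types.
\begin{itemize}
\item[(D)] $H$ acts in $\HH=L^2(\R^{dn})$, $\Delta$ is the Laplacian of any fixed Euclidean metric on $\R^{dn}$, and the potentials vary independently.
\item[(B), (F)] $H$ acts in the symmetric, respectively antisymmetric, subspace $\HH$ of $L^2(\R^{dn})$, $\Delta$ is the standard Laplacian, $V_j=V$, and $w_{ij}=w$ is even.
\end{itemize}

\noindent{\bf Assumption A1}: Each $V_j$ ranges over $V_j^\circ+\Sch$.

\medskip
\noindent{\bf Assumption A2}: Each $w_{ij}$ ranges over a closed convex set $\WW_{ij}\subset w_{ij}^\circ+\Sch$. The closed linear span of $\WW_{ij}-\WW_{ij}$ in $\Sch$ contains all real radial functions in $C_c^\infty(\R^d)$.

\medskip
Case (D) allows arbitrary masses. It also contains the translation invariant $(n+1)$-body problem with the center of mass removed, in coordinates relative to one particle. In A2 one may take all radial Schwartz functions, or only the nonnegative ones. The admissible families $p=(V_j,w_{ij})$ form a complete metrizable space $\PP$, and we write $H_p$, $U_p$ when the dependence matters. A property is \emph{generic} if it holds on a dense $G_\delta$ subset of $\PP$.

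\begin{theorem}\label{main}
Assume A0--A2. For generic $p\in\PP$, the operator $H_p$ on $\HH$ has no eigenvalue in its essential spectrum. In cases (B) and (F), one dense $G_\delta$ set of pairs $(V,w)$ serves for all $n$.
\end{theorem}

The theorem has a dynamical consequence, which is a many-body form of the selection of the ground state. In cases (B) and (F), write $H_n$, $\HH_n$ for $H$, $\HH$. Let $\EE_n$ be the bottom of the spectrum of $H_n$, with $\EE_0=0$, and let $e_0=\EE_1\le0$.

\begin{theorem}\label{dyn}
In case (B) or (F), let $V$ range over $\Sch$ and $w$ over the nonnegative radial functions in $\Sch$. For generic $(V,w)$ the following holds. For every $N$ and every unit vector $\psi_0\in\HH_N$ there are vectors $\psi_J$, $J\subset\{1,\dots,N\}$, with $\sum\norm{\psi_J}^2=1$ and
\begin{equation}\label{AC}
\lim_{t\to\infty}\Big\Vert e^{-itH_N}\psi_0-\sum_J\big(e^{-itH_{|J|}}\otimes e^{it\Delta}\big)\psi_J\Big\Vert=0 ,
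\end{equation}
where the first factor acts on the particles in $J$. If $n=|J|\ge1$, then in these variables $\psi_J$ lies in the spectral subspace
\begin{equation}\label{low}
\EE_n\le H_n<\EE_{n-1}\le\EE_n+|e_0| .
\end{equation}
If $\psi_0\in H^1$, then $|e_0|\sum_J|J|\,\norm{\psi_J}^2\ge-(\psi_0,H_N\psi_0)$.
\end{theorem}

The decomposition \eqref{AC} is asymptotic completeness \cite{SS,G}; see also \cite{LL}. What is new is \eqref{low}. The initial excitation energy may be of order $N$, but the final one is less than $|e_0|$, whatever the strength of the interaction. We do not treat spin, singular potentials, or a prescribed $w$.

The proof runs as follows. A category argument shows that, for generic $p$, no eigenvalue sits at a threshold and every eigenvalue survives all small changes of $p$. If a surviving eigenvalue were embedded, the golden rule amplitudes of \emph{every order} would vanish. We exhibit one of order $2n-1$ that does not.

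Its computation resembles one in \cite{T}. There, products of oscillating amplitudes are sorted by their \emph{phase factors}. Those with nonzero phase factor are removed order by order, a no-resonance hypothesis leaves only a short list of others, and the golden rule coefficients of these have a sign. Our phases are spatial, and we are free to choose them. A dyadic choice of frequencies replaces the no-resonance hypothesis. Exactly one product survives, up to relabeling, and it acts as an $n$-body potential concentrated at one point.

Producing new directions from rapid oscillations is familiar in geometric control \cite{AS}. Localizing at a point through the interaction of several waves is familiar in inverse problems \cite{KLU}. The use of Baire's theorem and of unique continuation follows \cite{AHS}.

\medskip
\noindent{\bf Example 1. Two particles}

Fix points $y_1\neq y_2$, a vector $\xi$ in the direction of $y_1-y_2$, and a large number $q$. One potential gives momentum $-q\xi$ to a particle near $y_1$. A second gives momentum $q\xi$ to a particle near $y_2$. A radial pair potential oscillating like $e^{iq|\xi||x|}$ takes both momenta back. After one or two of these three kicks the state is far from the energy shell, and the resolvent essentially divides by the kinetic energy. After all three it is back on the shell. The six orderings contribute with the same sign. To leading order, the third order amplitude is a nonzero multiple of $q^{-4-d}(\bar\Phi\Psi)(y_1,y_2)$.

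\medskip
\noindent{\bf Example 2. Assumption A2 dropped}

Let $w=0$, and let $-\Delta+V$ have lowest eigenvalues $e_0<e_1<0$ with $e_0<2e_1$. This is the resonance condition of \cite{T}, and it is open in $V$. Two bosons in the excited state have energy $2e_1$, which lies in the essential spectrum $[e_0,\infty)$. So pair forces are needed in Theorem \ref{main}.

\section{Preliminaries}

We write $(f,g)=\int\bar fg$, $\norm u$ for the $L^2$ norm, $\norm u_s=\norm{\bka X^su}$, and $\norm u_{[R]}$ for the $L^2$ norm over $|X|\le R$. Here $|X|$ and $\nabla$ refer to the metric of A0. Let $\DD$ be the Fr\'echet space of Schwartz functions in $\HH$. Put
\[
A=-\tfrac i2(X\cdot\nabla+\nabla\cdot X),\qquad H'=i[H,A]=-2\Delta-X\cdot\nabla U .
\]
The function $X\cdot\nabla U$ and all derivatives of $U$ are bounded, and they depend continuously on $p$ in the supremum norm. For Schwartz $u$ and real $E$,
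\begin{equation}\label{vir}
(u,H'u)=-2\Im\big((H-E)u,Au\big).
\end{equation}
A distributional solution of $(H-E)u=0$ is smooth, and it vanishes identically if it vanishes on a nonempty open set \cite[\S XIII.13]{RS}.

\subsection{Thresholds and the Mourre estimate}

To each term of $U$ associate its plane, $\{x_j=0\}$ or $\{x_i=x_j\}$. Let $\alpha\neq\{0\}$ be an intersection of such planes, the whole space included. Let $U^\alpha$ be the sum of the terms whose planes contain $\alpha$, and let $H^\alpha=-\Delta+U^\alpha$ on $L^2(\alpha^\perp)$. If $\alpha^\perp=\{0\}$, then $H^\alpha=0$ on $\mathbb C$. The eigenvalues of the operators $H^\alpha$ are the \emph{thresholds} of $H$. Since $\alpha\ne\{0\}$, the sum $U^\alpha$ contains at most $n-1$ of the $V_j$.

The Mourre estimate \cite{PSS,FH1} states that if $E\in\R$ is not a threshold, then there are an open interval $I\ni E$, a number $c>0$ and a compact operator $K$ with
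\begin{equation}\label{mourre}
1_I(H)H'1_I(H)\ge c\,1_I(H)+K .
\end{equation}
For the rest of this section we fix $p$ and a number $E$ that is not a threshold of $H=H_p$.

\begin{lemma}\label{M}
There are $c_0,C,R>0$ and a neighborhood $\mathcal O$ of $(p,E)$ such that for $(\tilde p,\tilde E)\in\mathcal O$, $\tilde H=H_{\tilde p}$ and $u\in H^2$,
\begin{equation}\label{M1}
c_0\norm u_{H^2}^2\le(u,\tilde H'u)+C\norm{(\tilde H-\tilde E)u}^2+C\norm u_{[R]}^2 .
\end{equation}
\end{lemma}

\pf At $(p,E)$, use \eqref{mourre} together with the bounds
\[
\norm{(1-1_I(H))u}_{H^2}\le C\norm{(H-E)u},\qquad \norm u_{H^2}\le C\norm u+C\norm{(H-E)u}.
\]
By compactness, $|(u,Ku)|\le\varepsilon\norm u^2+C_\varepsilon\norm u^2_{[R]}$ for some $R=R(\varepsilon)$. This gives \eqref{M1} at $(p,E)$. Small changes of $U$, $X\cdot\nabla U$ and $E$ in the supremum norm are absorbed by the left side. \epf

\subsection{Linear analysis at a non-threshold energy}

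The computation in the next lemma is that of Froese and Herbst \cite{FH2}.

\begin{lemma}[weighted estimate]\label{W}
For each $s\ge0$ there are $C_s,R_s$ such that for $(\tilde p,\tilde E)\in\mathcal O$, $u\in H^2$ and $f=(\tilde H-\tilde E)u$,
\begin{equation}\label{W1}
\norm u_s\le C_s\big(\norm f_{s+1}+\norm u_{[R_s]}\big).
\end{equation}
\end{lemma}

\pf For $0<\varepsilon<1$ let $F=s\log(\bka X/\bka{\varepsilon X})$. Then $\nabla F=gX$, where $g=s(1-\varepsilon^2)\bka X^{-2}\bka{\varepsilon X}^{-2}\ge0$. Suppose first that $u\in C_c^\infty$, and put $v=e^Fu$. Then
\[
(\tilde H-\tilde E)v=e^Ff-2igAv+kv,\qquad k=|\nabla F|^2-X\cdot\nabla g .
\]
Uniformly in $\varepsilon$ we have $g+|k|+|X\cdot\nabla k|\le C\bka X^{-2}$. Hence
\[
\norm{(\tilde H-\tilde E)v}\le\norm{e^Ff}+C\norm{\nabla v}_{-1}+C\norm v_{-1},
\]
and \eqref{vir} gives
\begin{align*}
(v,\tilde H'v)&=-2\Im(e^Ff,Av)-4\norm{g^{1/2}Av}^2-(v,(X\cdot\nabla k)v)\\
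&\le C\norm{e^Ff}_1\norm v_{H^1}+C\norm v_{-1}^2 .
\end{align*}
For every $\delta>0$ there is $R'$ with $\norm{\nabla v}_{-1}+\norm v_{-1}\le\delta\norm v_{H^2}+C_\delta\norm v_{[R']}$. Inserting these bounds in \eqref{M1} for $v$, we get, uniformly in $\varepsilon$,
\[
\norm{e^Fu}\le C_s\big(\norm{e^Ff}_1+\norm u_{[R_s]}\big).
\]
This extends to compactly supported $u\in H^2$ by density. For general $u$, apply it to $\theta(|X|/L)u$, where $\theta$ is a cutoff equal to $1$ near $0$. Since $F$ is bounded, the commutator with the cutoff contributes at most $C_\varepsilon\norm u_{H^1(|X|\ge cL)}$, which tends to $0$ as $L\to\infty$. Finally let $\varepsilon\to0$. \epf

We have $u=(1-\Delta)^{-1}[f+(1+\tilde E-U_{\tilde p})u]$, and $(1-\Delta)^{-1}$ gains two derivatives in each weighted space. So if $f$ is a Schwartz function, then so is $u$, and each Schwartz seminorm of $u$ is bounded by $C\norm u$ plus a seminorm of $f$. The constants are uniform when $\tilde p$ stays in a bounded finite dimensional family. In particular
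\[
\KK=\ker(H-E)\subset\HH
\]
is contained in $\DD$. Its unit ball is compact, so it has finite dimension. Let $P$ be the orthogonal projection onto $\KK$, and let $\RR=(H-E)\DD$.

\begin{lemma}[reduced resolvent]\label{G}
If $u\in\DD$, $Pu=0$ and $f=(H-E)u$, then
\begin{equation}\label{G1}
\norm u_{H^2}^2\le C\big(\norm f^2+|\Im(f,Au)|\big),\qquad \norm u\le C\norm f_1 .
\end{equation}
The space $\RR$ is closed in $\DD$, and $H-E:\DD\cap\ker P\to\RR$ has a continuous inverse $G$.
\end{lemma}

\pf If the first bound fails, there are $u_k$ with $Pu_k=0$ and $\norm{u_k}_{H^2}=1$ for which its right side tends to $0$. Every weak limit of $u_k$ lies in $\KK\cap\ker P=\{0\}$, so $\norm{u_k}_{[R]}\to0$. This contradicts \eqref{M1} and \eqref{vir}. The second bound follows from $|(f,Au)|\le C\norm f_1\norm u_{H^1}$. Thus every seminorm of $u$ is bounded by a seminorm of $f$, which gives the remaining claims. \epf

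We also need a scattering state at the given energy $E$, and not only at almost every energy.

\begin{lemma}[scattering state]\label{Phi}
If $E\in\ess(H)$, there is a nonzero tempered solution of $(H-E)\Phi=0$ that has the permutation symmetry of $\HH$ and satisfies $(\Phi,u)=0$ for all $u\in\KK$.
\end{lemma}

\pf The space $\RR\oplus\KK$ is closed in $\DD$. If it is a proper subspace, the Hahn--Banach theorem gives a nonzero continuous functional that vanishes on it. Composing with the projection onto $\HH$ gives $\Phi$. So suppose that $\RR\oplus\KK=\DD$.

For $\beta\in\DD$ let $f=(1-P)\beta$ and $\chi=Gf$. The number $(f,\chi)$ is real and $(P\beta,\chi)=0$. Hence, for every $\lambda\in\R$,
\[
\Im(f,A\chi)=\Im\big[((A-\lambda)\beta,\chi)-(AP\beta,\chi)\big].
\]
As $AP$ is bounded, \eqref{G1} gives
\begin{equation}\label{chi}
\norm\chi\le C\big(\norm\beta+\norm{(A-\lambda)\beta}\big),\qquad C\text{ independent of }\lambda .
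\end{equation}

Take unit vectors $v_k\in\DD$ with $v_k\rightharpoonup0$ and $(H-E)v_k\to0$. They are bounded in $H^2$. Since $e^{-i\tau A}He^{i\tau A}=-e^{2\tau}\Delta+U(e^{-\tau}X)$,
\begin{equation}\label{dil}
\norm{(H-E)e^{i\tau A}v_k}\le\norm{(H-E)v_k}+C|\tau|,\qquad|\tau|\le1 .
\end{equation}
For $\rho\in C_c^\infty(-1,1)$ define a $\DD$-valued function of $\lambda$ by
\[
v_k[\rho]=(2\pi)^{-1/2}\int\rho(\tau)e^{i\tau(A-\lambda)}v_k\,d\tau .
\]
It satisfies $(A-\lambda)v_k[\rho]=v_k[i\rho']$. Fix real $\rho_0,\rho_1\in C_c^\infty(-1,1)$ with $\rho_0=1$ on $[-\frac12,\frac12]$ and $\int\rho_1=1$. For $L\ge2$ put $\beta=v_k[\rho_0]$ and $\gamma=v_k[L\rho_1(L\,\cdot)]$. Plancherel's theorem in $\lambda$ gives
\[
1=\int(\gamma,\beta)\,d\lambda=\int\big[((H-E)\gamma,\chi)+(\gamma,P\beta)\big]\,d\lambda .
\]
Together with \eqref{chi} and \eqref{dil} it also gives, as $k\to\infty$ with $L$ fixed,
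\begin{gather*}
\int\norm\chi^2d\lambda\le C,\qquad\int\norm{(H-E)\gamma}^2d\lambda\le C/L+o(1),\\
\int\norm\gamma^2d\lambda\le CL,\qquad\int\norm{P\beta}^2d\lambda=\int\rho_0^2\,\norm{Pe^{i\tau A}v_k}^2d\tau=o(1).
\end{gather*}
Therefore $1\le CL^{-1/2}$, which is false for large $L$. \epf

\section{Persistent eigenvalues}

\begin{definition}
An eigenvalue $E$ of $H_p$ of finite multiplicity $r$ is \emph{persistent} if for each $\varepsilon>0$ and all $\tilde p\in\PP$ close enough to $p$, the operator $H_{\tilde p}$ has an eigenvalue of multiplicity at least $r$ within $\varepsilon$ of $E$.
\end{definition}

This section is devoted to the following result.

\begin{theorem}\label{rigid}
Assume A0--A2. A persistent eigenvalue of $H_p$ that is not a threshold does not belong to $\ess(H_p)$.
\end{theorem}

Fix such $p$ and $E$, and a unit vector $\Psi\in\KK$. We first show that the perturbation series of $\Psi$ exists to all orders. We then insert oscillating potentials, remove the non-resonant terms, and evaluate the one that is left.

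\subsection{Equations}

Let $\mathcal B$ be the space of functions $\sum W_j(x_j)+\sum v_{ij}(x_i-x_j)$, where $W_j,v_{ij}\in C_c^\infty(\R^d)$ are complex valued and the $v_{ij}$ are radial. In cases (B) and (F) we require that they do not depend on the indices.

\begin{lemma}\label{series}
Let $\Omega$ be a finite set and let $B_a\in\mathcal B$ for $a\in\Omega$. Put $\Psi_\emptyset=\Psi$. There are $\Psi_S\in\DD\cap\ker P$ and $E_S\in\mathbb C$, for $\emptyset\ne S\subset\Omega$, such that
\begin{equation}\label{RS}
(H-E)\Psi_S+F_S=\sum_{\emptyset\ne T\subset S}E_T\Psi_{S\setminus T},\qquad F_S:=\sum_{a\in S}B_a\Psi_{S\setminus a}.
\end{equation}
\end{lemma}

\pf Pairing \eqref{RS} with $\Psi$ gives $E_S=(\Psi,F_S)$, and then $\Psi_S$ is obtained by applying $G$. So a solution is unique if it exists.

\medskip\noindent{\bf Step 1.} Admissible directions.

Suppose first that $B_a=U_{p_a}-U_p$ with $p_a\in\PP$. For small $t_a\ge0$, convexity shows that $H+B(t)$, with $B(t)=\sum t_aB_a$, is admissible. By persistence it has an eigenvalue $E(t)$, tending to $E$ as $t\to0$, whose eigenspace $\KK(t)$ has dimension at least $\dim\KK$.

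Let $u\in\KK(t)$. By Lemma \ref{W}, $u\in\DD$ and $\norm u_1\le C\norm u$. By \eqref{G1},
\[
\norm{(1-P)u}\le C\norm{(E(t)-E-B(t))u}_1=o(1)\norm u .
\]
Thus $P:\KK(t)\to\KK$ is injective, and hence bijective, for small $t$. Let $\Psi(t)\in\KK(t)$ satisfy $P\Psi(t)=\Psi$. Then $\norm{\Psi(t)}\le2$, so $\Psi(t)$ is bounded in $\DD$. Moreover
\begin{equation}\label{fix}
E(t)-E=(\Psi,B(t)\Psi(t)),\qquad\Psi(t)=\Psi+G\big[(E(t)-E-B(t))\Psi(t)\big].
\end{equation}

Suppose that $\Psi(t)$ is a polynomial in $t$ plus $O(|t|^k)$ in $\DD$. This is true for $k=0$. By the first identity in \eqref{fix}, $E(t)-E$ is a polynomial without constant term plus $O(|t|^{k+1})$. So the bracket in the second identity is a polynomial of degree at most $k$ plus $O(|t|^{k+1})$. The bracket lies in the closed subspace $\RR$, so every continuous functional vanishing on $\RR$ vanishes on the coefficients of this polynomial. These coefficients therefore lie in $\RR$, and we may apply $G$ term by term. This gives the expansion of $\Psi(t)$ with error $O(|t|^{k+1})$.

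Hence $\Psi(t)$ and $E(t)$ have Taylor expansions of every order. Their coefficients of $\prod_{a\in S}t_a$ solve \eqref{RS}.

\medskip\noindent{\bf Step 2.} General directions.

Fix all entries except one, $B_a$. The unknowns with $a\notin S$ do not depend on $B_a$. The equations with $a\in S$ are linear in $B_a$ and the other unknowns jointly. So the set of $B_a$ for which \eqref{RS} is solvable, if nonempty, is a complex linear space. It is closed under uniform convergence of all derivatives, by induction on $|S|$, because $\RR$ is closed and $G$ is continuous. By A1 and A2, the closed complex span of the differences $U_{\tilde p}-U_p$ contains $\mathcal B$. Starting from Step 1 and replacing one entry at a time, we obtain the lemma. \epf

\subsection{Decomposition by phase factors}

Fix $Y=(y_1,\dots,y_n)$ such that the distances $|y_i-y_j|$, $i<j$, are positive and all different. Such $Y$ are dense in $\R^{dn}$. Put
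\[
r_j=|y_j-y_n|,\quad\xi_j=2^j\,\frac{y_j-y_n}{r_j}\quad(j<n),\qquad\xi_n=-\sum_{j<n}\xi_j .
\]
Let $\theta\in C_c^\infty(-1,1)$ equal $1$ near $0$. For a small $\delta>0$ and a large $q$ define
\begin{align*}
W_j(x)&=\theta\big(|x-y_j|/\delta\big)\,e^{iq\varphi_j(x)},\qquad 1\le j\le n,\\
v_j(x)&=\theta\big((|x|-r_j)/\delta\big)\,e^{iq2^j|x|},\qquad 1\le j<n,
\end{align*}
where $\varphi_j(x)=-\xi_j\cdot(x-y_j)+\frac12|x-y_j|^2$.

Let $\Omega$ consist of the \emph{one-body labels} $1,\dots,n$ and the \emph{pair labels} $1',\dots,(n-1)'$, so that $m:=|\Omega|=2n-1$. In case (D) put
\[
B_j=W_j(x_j),\qquad B_{j'}=v_j(x_j-x_n).
\]
In cases (B) and (F) put
\[
B_j=\sum_iW_j(x_i),\qquad B_{j'}=\sum_{i<l}v_j(x_i-x_l).
\]

A \emph{placement} $\ell$ of $S\subset\Omega$ is a choice of one summand of $B_a$ for each $a\in S$. Thus it puts each one-body label of $S$ on a particle and each pair label of $S$ on a pair of particles. We have
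\[
\prod_{a\in S}B_a=\sum_\ell b_\ell\,e^{iq\Theta_\ell},
\]
where $b_\ell$ is the product of the chosen cutoffs and the \emph{phase factor} $\Theta_\ell$ is the sum of the chosen phases. Let $Z_\ell$ be the closed set on which the arguments of all these cutoffs lie in $[-1,1]$. For small $\delta$, the function $\Theta_\ell$ is smooth near $Z_\ell$, and its derivatives of each positive order are bounded on $Z_\ell$.

The \emph{standard} placement of $\Omega$ puts $j$ on particle $j$ and $j'$ on the pair $\{j,n\}$. Its phase factor is
\begin{equation}\label{Theta}
\Theta(X)=\sum_{j<n}2^j|x_j-x_n|+\sum_{j\le n}\varphi_j(x_j).
\end{equation}
This function is strictly convex and $\nabla\Theta(Y)=0$. So $Y$ is its only critical point, and the Hessian there is positive definite. A placement is \emph{resonant} if it is the standard one up to a permutation of the particles. There is one resonant placement in case (D), and there are $n!$ in cases (B) and (F).

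\begin{lemma}[no other resonance]\label{NR}
If $\delta$ is small and $\ell$ is a non-resonant placement of a nonempty set $S\subset\Omega$, then $\max_i|\partial_{x_i}\Theta_\ell|\ge1$ on $Z_\ell$.
\end{lemma}

\pf Suppose that $|\partial_{x_i}\Theta_\ell|<1$ for all $i$ at some point of $Z_\ell$. We show that $\ell$ is resonant. We use the following fact: a nonempty sum of vectors with distinct lengths $2^j$, $j\ge1$, has length at least $2$.

The balls $|x-y_j|\le\delta$ are disjoint, so no particle carries two one-body labels. A pair label $j'$ contributes a vector of length $2^j$ to the gradient at each of its two particles. By the fact above, both must also carry one-body labels, say $k$ and $l$. Then $\big||y_k-y_l|-r_j\big|\le3\delta$. Since the distances are all different, $\{k,l\}=\{j,n\}$. Thus if $j'\in S$, then $j,n\in S$, and $j'$ joins the two particles that carry them.

Conversely, let $j\in S$ with $j<n$. If $j'\notin S$, the gradient at the particle carrying $j$ is $-\xi_j+O(\delta)$, which is too long. So $j'\in S$.

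Since $S$ is nonempty, it follows that $n\in S$. The gradient at the particle carrying $n$ is
\[
-\xi_n-\sum_{j'\in S}\xi_j+O(\delta)=\sum_{j<n,\ j'\notin S}\xi_j+O(\delta).
\]
By the same fact the last sum is empty. Hence $S=\Omega$ and $\ell$ is resonant. \epf

\subsection{Normal form for the non-resonant terms}

We now fix $\delta$ and let $q\to\infty$. A quantity is \emph{negligible} if it is $O(q^{-L})$ for every $L$, in every Schwartz seminorm if it is a function. A \emph{wave of order $\nu$ on $\ell$} is a formal series
\[
e^{iq\Theta_\ell}\sum_{k\ge0}q^{-\nu-k}f_k ,
\]
where the $f_k$ are Schwartz functions supported in $Z_\ell$ and independent of $q$. We call $f_0$ its leading amplitude.

We write $u\sim u'$ for a function $u$ and a finite sum $u'$ of waves if, for each seminorm and each $L$, all sufficiently long partial sums of $u'$ approximate $u$ to $O(q^{-L})$. Statements that an expression involving waves is negligible are understood in the same way. Multiplication by $B_a$ costs only a fixed power of $q$ in each seminorm, so it preserves these relations.

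Let $\ell$ be nonempty and non-resonant. We have
\[
e^{-iq\Theta_\ell}(H-E)e^{iq\Theta_\ell}=q^2|\nabla\Theta_\ell|^2-iq(2\nabla\Theta_\ell\cdot\nabla+\Delta\Theta_\ell)+(H-E),
\]
and $|\nabla\Theta_\ell|$ is bounded below on $Z_\ell$ by Lemma \ref{NR}. Solving recursively in powers of $q$, we obtain two facts.
\begin{itemize}
\item[(i)] Each wave of order $\nu$ on $\ell$ is the image under $H-E$ of a unique wave of order $\nu+2$ on $\ell$, whose leading amplitude is $f_0/|\nabla\Theta_\ell|^2$.
\item[(ii)] Consequently, the pairing of a wave on $\ell$ with any tempered solution of $(H-E)u=0$ is negligible.
\end{itemize}
Define positive functions $c_\ell$ on $Z_\ell$, for placements of proper subsets $S$ of $\Omega$, by
\begin{equation}\label{c}
c_\emptyset=1,\qquad c_\ell=|\nabla\Theta_\ell|^{-2}\sum_{a\in S}c_{\ell\setminus a}.
\end{equation}

\begin{lemma}[normal form]\label{NF}
Let $\Psi_S,E_S$ be given by Lemma \ref{series} for the potentials above, and let $\emptyset\ne S\subset\Omega$.

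(1) $F_S$ is asymptotic to a sum, over the placements $\ell$ of $S$, of waves of order $2|S|-2$ with leading amplitudes $(-1)^{|S|-1}\big(\sum_{a\in S}c_{\ell\setminus a}\big)b_\ell\Psi$.

(2) If $S\neq\Omega$, then $E_S$ is negligible, and $\Psi_S$ is asymptotic to a sum, over the same placements, of waves of order $2|S|$ with leading amplitudes $(-1)^{|S|}c_\ell b_\ell\Psi$.

In cases (B) and (F), the waves on placements that differ by a permutation are mapped to one another by that permutation, with its sign in case (F).
\end{lemma}

\pf We use induction on $|S|$. Part (1) follows from the definition of $F_S$ and from part (2) for the sets $S\setminus a$, or from $\Psi_\emptyset=\Psi$ if $|S|=1$.

Let $S\ne\Omega$. All its placements are non-resonant, so $E_S=(\Psi,F_S)$ is negligible by (ii). The $E_T$ with $T\subsetneq S$ are negligible by induction, and each seminorm of $\Psi_{S\setminus T}$ grows at most polynomially in $q$. Hence the right side of \eqref{RS} is negligible.

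By (i) there is a sum $u$ of waves with $-F_S\sim(H-E)u$. By \eqref{c} its leading amplitudes are those stated in (2). The construction commutes with permutations, so the partial sums of $u$ lie in $\DD$. By (ii), $Pu$ is negligible. For each partial sum $\tilde u$ of $u$,
\[
\Psi_S-\tilde u=G(H-E)(\Psi_S-\tilde u)-P\tilde u .
\]
Since $G$ is continuous and does not depend on $q$, we conclude that $\Psi_S\sim u$. \epf

\subsection{The resonant term}

\noindent\textsc{Proof of Theorem \ref{rigid}:} Suppose that $E\in\ess(H)$, and take $\Phi$ from Lemma \ref{Phi}. Pair \eqref{RS} for $S=\Omega$ with $\Phi$. Since $(H-E)\Phi=0$ and $(\Phi,\Psi)=0$,
\begin{equation}\label{FGR}
(\Phi,F_\Omega)=\sum_{\emptyset\ne T\subsetneq\Omega}E_T\,(\Phi,\Psi_{\Omega\setminus T}).
\end{equation}
The right side is negligible by Lemma \ref{NF} (2).

Expand the left side by Lemma \ref{NF} (1). The non-resonant placements give negligible terms by (ii). The resonant placements all give the same contribution, because $\Phi$ and $\Psi$ have the same permutation symmetry. For the standard placement $\ell$ this contribution is
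\[
q^{-2(m-1)}\sum_{k\ge0}q^{-k}\int e^{iq\Theta}\,\bar\Phi f_k\,dX,\qquad f_0=\Big(\sum_{a\in\Omega}c_{\ell\setminus a}\Big)b_\ell\Psi .
\]
Here the $f_k$ have compact support, $\Phi$ is smooth, $b_\ell(Y)=1$, and every $c_{\ell\setminus a}(Y)$ is positive. The only critical point of \eqref{Theta} is $Y$, and it is nondegenerate. The method of stationary phase \cite[Theorem 7.7.5]{Ho} therefore gives
\[
(\Phi,F_\Omega)=q^{-2(m-1)-dn/2}\,e^{iq\Theta(Y)}\Big(\kappa\,\bar\Phi(Y)\Psi(Y)+O(q^{-1})\Big),\qquad\kappa\ne0 .
\]
Comparing with \eqref{FGR}, we find $\bar\Phi(Y)\Psi(Y)=0$.

This holds for a dense set of $Y$, so $\bar\Phi\Psi\equiv0$. Then $\Phi$ vanishes on the nonempty open set $\{\Psi\ne0\}$. By unique continuation $\Phi=0$, a contradiction. \epf

\section{Generic potentials}

It remains to show that the hypotheses of Theorem \ref{rigid} hold generically. We use one compactness remark. Let $p_k\to p$ and $E_k\to E$, and let $u_k$ be unit vectors with $H_{p_k}u_k=E_ku_k$. Then a subsequence converges weakly in $H^2$, and strongly in $L^2$ on balls, to some $u$ with $H_pu=Eu$ and $\norm u\le1$. The same is true for each $H^\alpha$.

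\subsection{Thresholds and persistence}

\begin{lemma}\label{thr}
For generic $p$, no eigenvalue of $H_p$ is a threshold.
\end{lemma}

\pf For a subspace $\alpha$ as in \S2.1 and $R\in\mathbb N$, let $\mathcal F_{\alpha,R}$ be the set of $p$ for which there are $E\in[-R,R]$ and unit vectors $u\in\HH$, $\eta\in L^2(\alpha^\perp)$ with
\[
H_pu=Eu,\qquad H_p^\alpha\eta=E\eta,\qquad\norm u_{[R]}^2,\ \norm\eta_{[R]}^2\ge1-\tfrac1{2n}.
\]
These countably many sets contain every $p$ with an eigenvalue at a threshold. They are closed by the compactness remark, since normalizing a limit does not decrease its local norm. We show that they have no interior.

Suppose that $p$ is an interior point. Choose $W\in C_c^\infty(\R^d)$ with $0\le W\le1$ and $W(x_j)=1$ for all $j$ whenever $|X|\le R$. Add $tW$ to every $V_j$. This adds $tB$ to $H$ and $tB^\alpha$ to $H^\alpha$, where $B=\sum W(x_j)$ and $0\le B^\alpha\le n-1$. For every small $t$ choose $E_t,u_t,\eta_t$ as above. Then $(u_t,Bu_t)\ge n-\frac12$.

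The pairs $(u_t,\eta_t)$ form an uncountable family in a separable space. So there are $t$ and $t_k\ne t$ with $(u_{t_k},\eta_{t_k})\to(u_t,\eta_t)$ in norm. The eigenvalue equations give, for large $k$,
\[
\frac{(u_t,Bu_{t_k})}{(u_t,u_{t_k})}=\frac{E_{t_k}-E_t}{t_k-t}=\frac{(\eta_t,B^\alpha\eta_{t_k})}{(\eta_t,\eta_{t_k})}.
\]
The left side has a limit at least $n-\frac12$, and the right side a limit at most $n-1$. This is a contradiction. \epf

\begin{lemma}\label{pers}
For generic $p$, every eigenvalue of $H_p$ of finite multiplicity is persistent.
\end{lemma}

\pf Let $I$ be a compact interval with rational endpoints, and let $r,R\in\mathbb N$. Let $\mathcal F_{I,r,R}$ be the set of $p$ such that, for some $E\in I$, $\ker(H_p-E)$ contains an $r$-dimensional subspace on which $\norm u_{[R]}\ge\frac12\norm u$.

This set is closed. Indeed, apply the compactness remark to orthonormal bases of such subspaces. The limits $u^1,\dots,u^r$ satisfy
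\[
\Big\Vert\sum z_iu^i\Big\Vert_{[R]}\ge\tfrac12|z|\ge\tfrac12\Big\Vert\sum z_iu^i\Big\Vert,\qquad z\in\mathbb C^r,
\]
so they span a subspace of the required kind.

The boundary of a closed set is nowhere dense. Hence a generic $p$ lies on none of the boundaries of the sets $\mathcal F_{I,r,R}$. Let $E$ be an eigenvalue of multiplicity $r$ for such a $p$. If $R$ is large, then $p\in\mathcal F_{I,r,R}$ for every $I\ni E$, and so $p$ is an interior point of each of these sets. As $I$ may be arbitrarily short, $E$ is persistent. \epf

\subsection{Proofs of the main theorems}

\noindent\textsc{Proof of Theorem \ref{main}:} By Baire's theorem, the conclusions of Lemmas \ref{thr} and \ref{pers} hold together on a dense $G_\delta$ set. Let $p$ belong to it, and let $E$ be an eigenvalue of $H_p$. It is not a threshold, so it has finite multiplicity by \S2.2, and hence it is persistent. By Theorem \ref{rigid}, $E\notin\ess(H_p)$. In cases (B) and (F) the space $\PP$ does not depend on $n$, and we intersect over all $n$. \epf

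\noindent\textsc{Proof of Theorem \ref{dyn}:} Take $(V,w)$ in the set given by Theorem \ref{main}. We use asymptotic completeness for short-range potentials \cite{SS,G}, in the following form. Let $\Delta_\alpha$ be the Laplacian along $\alpha$, and let $\HH_{pp}$ denote the closed span of the eigenvectors. The strong limits of $e^{itH}e^{-it(H^\alpha-\Delta_\alpha)}$ as $t\to\infty$ exist on $\HH_{pp}(H^\alpha)\otimes L^2(\alpha)$. They are isometric, they intertwine the two dynamics, and $L^2(\R^{dN})$ is the orthogonal sum of their ranges and $\HH_{pp}(H)$.

Since $w\ge0$, the internal Hamiltonian of a cluster of two or more particles away from the trap has no eigenvalue $\le0$. It has no positive eigenvalue by \cite{FH2}. So the only channels are those in which a set $J$ of particles is bound in the trap and the others are free. This gives \eqref{AC}. Permutations of $J$ commute with the corresponding wave operator, so $\psi_J$ has the symmetry of $\psi_0$ in these variables. Thus $\psi_J\in\HH_{pp}(H_n)\otimes L^2$, with $n=|J|$ and $H_n$ acting in $\HH_n$.

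By the HVZ theorem, $[\EE_{n-1},\infty)\subset\ess(H_n)$. So Theorem \ref{main} shows that every eigenvalue of $H_n$ is less than $\EE_{n-1}$. Dropping the interaction of one particle with the others, and using $\HH_n\subset L^2(\R^d)\otimes\HH_{n-1}$, we get $\EE_n\ge e_0+\EE_{n-1}$. This proves \eqref{low}, and also $\EE_n\ge ne_0$. Finally, the intertwining property gives
\[
(\psi_0,H_N\psi_0)\ge\sum_J\EE_{|J|}\norm{\psi_J}^2\ge e_0\sum_J|J|\,\norm{\psi_J}^2 .
\]
\epf

\end{document}
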